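\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{para}[theorem]{}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}

\begin{document}
\title{Andersen Filtration on the Walls\\ and at Roots of Unity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We compute the layers of the Andersen filtration in category $\cO$ for all
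deformation directions in the closed dominant chamber. From this we deduce
Andersen's conjecture for quantum groups, for all weights, at odd roots of
unity of order above the Coxeter number (prime to $3$ in type $G_2$) and at
all roots of unity where the Kazhdan--Lusztig equivalence holds.
\end{abstract}

\section{Introduction}

Andersen \cite{And97} filtered the space of homomorphisms from a Weyl module
to a tilting module. He conjectured that for a quantum group at a root of
unity the layers are counted by parabolic Kazhdan--Lusztig polynomials.
Soergel \cite{So08} carried the definition over to category $\cO$ and proved
the analogous formula for the deformation of highest weights in the direction
$\rho$. Williamson's local Hodge theory \cite{Wil16} extends it to all regular
dominant directions, and he showed that it fails for some regular directions
which are not dominant. Andersen's own conjecture has stayed open, and was
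recently restated by Belkale and Fakhruddin \cite{BF26}. The subject of this
article is the directions lying on walls, and the conjecture itself.

Here are the formulas. We write
$h_{y,x}=v^{l(x)-l(y)}P_{y,x}(v^{-2})$ for the Kazhdan--Lusztig polynomials
and $(k_{y,x})$ for the inverse matrix. Let $\lambda$ be a regular
antidominant weight with integral Weyl group $W$. We deform along a dominant
direction $\gamma$ with stabilizer $W_I$. Then Theorem \ref{MA} says that the
Andersen filtration $F$ on $\Hom(\Delta(y\cdot\lambda),T(x\cdot\lambda))$
satisfies
\[
\sum_{i\ge 0}\dim (F^i/F^{i+1})\,v^i=\sum_{w\in W_Iy}k_{y,w}\,h_{w,x}.
\]
For $I=\emptyset$ this is the formula of Soergel and Williamson. In general
the right hand side is a coefficient with respect to the hybrid basis of
Grojnowski and Haiman \cite{GH07}, see also \cite{XZ26}. The theorem covers
singular weights and affine Lie algebras at negative level as well. For a
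quantum group, with $W$ the affine and $W_I$ the finite Weyl group,
Theorem \ref{MB} gives Andersen's formula
\[
\sum_{i\ge 0}\dim (F^i/F^{i+1})\,v^i=\sum_{u\in W_I}(-v)^{l(u)}h_{uy,x}.
\]
The two are related because moving the quantum parameter corresponds to moving
the level of an affine Lie algebra, and this direction lies on all finite
walls.

The proofs are completed in the last section. Sections \ref{SB}--\ref{HL}
concern Soergel bimodules for an arbitrary Coxeter group. Elias and Williamson
\cite{EW14} factor the Lefschetz operator through the first differential of a
Rouquier complex. Using \cite{Wil16} we show that the whole complex can be
polarized so that the Lefschetz operator is its Laplacian. This identity does
not involve $\gamma$, and it yields hard Lefschetz and the Hodge--Riemann
relations on the walls. Sections \ref{BT} and \ref{DQ} pass to representation
theory. We do not need a deformed equivalence between quantum groups and
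affine Lie algebras. Instead we show that the undeformed category determines
the leading term of the quantum deformation, in the spirit of the deformation
theory of Koszul algebras \cite{BG96,BLPPW}. By hard Lefschetz the leading
term suffices.

The closest results on the Jantzen filtration are those of Beilinson and
Bernstein \cite{BB93} and, for $q$-Schur algebras, of Shan \cite{Sha12}.
K\"ubel \cite{Kub12} compares the two filtrations in category $\cO$, and
Droschl \cite{Dro26} applies relative hard Lefschetz to generalized Jantzen
filtrations in another setting. Our result on quantum groups is complete in
type $A$. In each other type it leaves out at most finitely many roots of
unity, for which we lack a description of the undeformed tilting modules.

\section{The Andersen filtration}

\begin{para}\label{comb}
Let $(W,S)$ be a Coxeter system and $J\subset S$ a subset with $W_J$ finite.
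Let $\Lambda$ be the set of longest representatives of the cosets $xW_J$, with
the Bruhat order. From now on $(k_{y,x})$ is the inverse of the matrix
$(h_{y,x})_{y,x\in\Lambda}$. For $I\subset S$ put
\[
g^I_{y,x}=\sum_{w\in\Lambda\cap W_IyW_J}k_{y,w}\,h_{w,x}.
\]
Call $y\in\Lambda$ \emph{good} if $sy>y$ for all $s\in I$, and \emph{bad}
otherwise. For good $y$ we have $\Lambda\cap W_IyW_J=W_Iy$ and
$h_{uy,u'y}=h_{u,u'}$ for $u,u'\in W_I$. Hence $k_{y,uy}=(-v)^{l(u)}$ and
\begin{equation}\label{anti}
g^I_{y,x}=n_{y,x}:=\sum_{u\in W_I}(-v)^{l(u)}h_{uy,x}.
\end{equation}
For good $x$ these are the parabolic polynomials $n_{y,x}$ of \cite{So97}.
For bad $x$ the sum vanishes, since $h_{w,x}=v\,h_{sw,x}$ whenever $sx<x$ and
$sw>w$.
\end{para}

\begin{para}\label{setO}
Put $A=\C[[\hbar]]$. We work in two settings. In the first, $\g$ is a complex
semisimple or an untwisted affine Lie algebra, and $\lambda$ is a weight such
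that $\langle\lambda+\rho,\alpha^\vee\rangle\notin\{1,2,\dots\}$ for all
positive real roots $\alpha$. In the affine case we assume that $\lambda+\rho$
is real, has negative rational level and is integral on the finite coroots.
Let $(W,S)$ be the integral Weyl group and $W_J$ the stabilizer of $\lambda$
under the dot action. Let $\gamma$ be a real weight with
$\langle\gamma,\alpha_s^\vee\rangle\ge0$ for all $s\in S$, and let $I$ consist
of those $s$ for which equality holds. Replacing highest weights $\mu$ by
$\mu+\hbar\gamma$, we get as in \cite{So08} deformations $\Delta_A(\mu)$,
$\nabla_A(\mu)$, $T_A(\mu)$ of the Verma, dual Verma and indecomposable
tilting modules.
\end{para}

\begin{para}\label{setQ}
In the second setting $\g$ is simple of finite dimension and $U_\zeta$ is
Lusztig's quantum group at a complex root of unity $\zeta$. We take the simply
connected form and finite dimensional modules of type $1$. Now
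$\Delta_A(\mu)$, $\nabla_A(\mu)$, $T_A(\mu)$ are the Weyl, dual Weyl and
indecomposable tilting modules for the quantum group over $A$ with parameter
$q=\zeta e^\hbar$.

Normalize short roots by $(\alpha,\alpha)=2$ and let $\ell_\alpha$ be the
order of $\zeta^{(\alpha,\alpha)}$. The reflections in the hyperplanes
$\langle\mu+\rho,\alpha^\vee\rangle\in\ell_\alpha\Z$ generate $W$. The set $S$
comes from the walls of the lowest dominant alcove, and $W_I$ is the finite
Weyl group. Let $\nu$ be an integral weight in the closure of that alcove,
with stabilizer $W_J$. The dominant weights in its orbit are the $x\cdot\nu$
with $x\in\Lambda$ good.
\end{para}

\begin{para}\label{def}
In both settings composition is a pairing of free $A$-modules
\[
\Hom(\Delta_A(\mu),T_A(\mu'))\times\Hom(T_A(\mu'),\nabla_A(\mu))\to A .
\]
The elements of the first module which pair into $\hbar^iA$ with all of the
second have an image $F^i\subset\Hom(\Delta(\mu),T(\mu'))$. This is the
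\textbf{Andersen filtration}. We put
\[
a_{\mu,\mu'}(v)=\sum_{i\ge0}\dim(F^i/F^{i+1})\,v^i .
\]
The coefficient of $v^i$ is the number of elementary divisors $\hbar^i$ of the
pairing. In the first setting the pairing may be degenerate, and then
$\bigcap F^i\neq0$.

Let $\chi_\mu:\End T_A(\mu)\to A$ be the action on the highest weight space.
As $\operatorname{Ext}^1(\Delta_A,\nabla_A)=0$, the two modules above are
quotients of $\Hom(T_A(\mu),T_A(\mu'))$ and $\Hom(T_A(\mu'),T_A(\mu))$. So we
may equally count the nonzero elementary divisors of the pairing
$(a,b)\mapsto\chi_\mu(ba)$ between these.
\end{para}

\begin{theorem}\label{MA}
In the setting of \ref{setO} we have
$a_{y\cdot\lambda,\,x\cdot\lambda}=g^I_{y,x}$ for all $x,y\in\Lambda$.
\end{theorem}

\begin{theorem}\label{MB}
In the setting of \ref{setQ}, assume one of the following.
\begin{enumerate}
\item[\rm(a)] The order of $\zeta$ is odd, exceeds the Coxeter number, and is
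prime to $3$ in type $G_2$.
\item[\rm(b)] The Kazhdan--Lusztig equivalence holds for $\zeta$.
\end{enumerate}
Then $a_{y\cdot\nu,\,x\cdot\nu}=n_{y,x}$ for all $\nu$ and all good
$x,y\in\Lambda$.
\end{theorem}

\begin{para}\label{KL}
Condition (b) means the following. There is a negative rational $\kappa$ with
$\zeta=\exp(-\pi i/D\kappa)$, where $D$ is the lacing number, such that the
Kazhdan--Lusztig category $\cO_\kappa$ at shifted level $\kappa$, with its
braiding and its balancing $\exp(2\pi iL_0)$, admits a braided tensor
equivalence to $U_\zeta$-mod preserving Weyl modules and their labels. By
\cite{KL94,Lus94}, see \cite[Theorem 7.1]{Tan04}, this holds for every $\zeta$
in type $A$. It holds in types $D_n$, $E_6$, $E_7$, $E_8$ if the order of
$\zeta^2$ is at least $3$, $14$, $20$, $32$ respectively, and in each of the
other types once the order is large enough.
\end{para}

\section{Singular bimodules}\label{SB}

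\begin{para}\label{facts}
Let $(W,S)$ be any Coxeter system with $S$ finite. Let $V$ be the real
representation used in \cite{EW14,Wil16}. Its simple roots $\alpha_s\in V^*$
are linearly independent, as are its simple coroots, and
$\langle\alpha_s,\alpha_t^\vee\rangle=-2\cos(\pi/m_{st})$. We allow an
additional trivial summand, which only extends scalars. Let $R$ be the ring of
polynomial functions on $V$, with $V^*$ in degree two.

For $x\in\Lambda$ let $B_x$ be the self-dual indecomposable singular Soergel
$R$-$R^{W_J}$-bimodule. Let $\cB$ be the category of finite direct sums of the
$B_x$, with homomorphisms of all degrees. We write $\Hom_{<y}$ for the span of
the maps which factor through some $B_w$ with $w<y$. The following facts are
due to \cite{Wil11,EW14,LW14} and, for the singular complexes, to
\cite{Pat19}, where all of them can be found.
\begin{enumerate}
\item[(B1)] $\Hom(B_y,B_x)$ is a graded free left $R$-module of graded rank
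$\sum_{w\in\Lambda}h_{w,y}h_{w,x}$.
\item[(B2)] $M_y(B)=\Hom(B_y,B)/\Hom_{<y}$ is, up to shift, naturally the
submodule of $B$ on which $br=y(r)b$. The module $M_y(B_x)$ is graded free of
rank $h_{y,x}$. We write $\chi_y:\End B_y\to M_y(B_y)=R$ for the projection.
\item[(B3)] $B_x$ carries a nondegenerate symmetric invariant form with values
in $R$, unique up to a scalar.
\item[(B4)] The minimal Rouquier complex of $x$ is a bounded complex
\[
\cdots\xrightarrow{\partial}E^2\xrightarrow{\partial}E^1
\xrightarrow{\partial}E^0=B_x,\qquad
E^i=\bigoplus_{w<x}U^i_w\otimes B_w\quad(i\ge1)
\]
with $\partial$ of degree one. For every $B\in\cB$ the complex
$\Hom(B,E^\bullet)$ resolves $\Hom(B,B_x)/\Hom_{<x}$. For $y\ne x$ the complex
$M_y(E^\bullet)$ is exact.
\end{enumerate}
Euler characteristics give $k_{w,x}=\sum_i(-v)^i\dim U^i_w$. In particular
$U_w^i=0$ unless $i\equiv l(x)-l(w)$ modulo $2$. In the lowest degree (B4)
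shows that $\partial$ identifies $U^1_w$ with $\Hom^1(B_w,B_x)$.
\end{para}

\begin{lemma}\label{quad}
For a finite lower ideal $\Gamma\subset\Lambda$ the algebra
$\End(\bigoplus_{w\in\Gamma}B_w)\otimes_R\R$ is generated in degrees $0$ and
$1$, with quadratic relations.
\end{lemma}

\begin{proof}
Filter by the ideals of maps factoring through lower and lower objects. The
subquotient for $w$ is a quotient of
$\Hom(B_w,-)/\Hom_{<w}\otimes_R\Hom(-,B_w)/\Hom_{<w}$, and is equal to it by
the ranks in (B1) and (B2). So the algebra is quasi-hereditary, with standard
modules $(\Hom(-,B_x)/\Hom_{<x})\otimes_R\R$. These have linear projective
resolutions by (B4), and (B3) gives the same on the other side. By
\cite[Theorem 1]{ADL03} the algebra is Koszul, hence quadratic.
\end{proof}

\begin{para}\label{HR}
A \emph{polarization} of $\bigoplus U_w\otimes B_w$ is a choice of
nondegenerate symmetric forms on the $U_w$. A map $u$ of polarized objects has
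an adjoint $u^*$, and $M_y(B)$ has the symmetric form
$\beta(a,b)=\chi_y(a^*b)$.

Fix $y$ and $\gamma\in V$. Let $M(B)$ be the real vector space obtained from
$M_y(B)$ by evaluation at $\gamma$. It is filtered by the images $M^{\le k}$
of the elements of degree $\le k$. Let $N(B)$ be its quotient by the radical
of $\beta$, with the quotient filtration. Since maps have adjoints, $N$ is a
functor.

We say that a filtered space $N$ with a symmetric form satisfies
$\mathrm{HR}_d$ if the filtration jumps only in degrees $k\equiv d$ modulo
$2$, the form is nondegenerate on each $N^{\le k}$, and it is definite of sign
$(-1)^{(d-k)/2}$ on
\[
P^k=N^{\le k}\cap(N^{\le k-1})^\perp .
\]
\end{para}

\begin{theorem}[Williamson]\label{W}
The forms on the $B_x$ can be normalized so that, whenever
$\langle\alpha_s,\gamma\rangle>0$ for all $s\in S$, the space $M(B_x)$
satisfies $\mathrm{HR}_{l(x)-l(y)}$ for all $y\le x$.
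\end{theorem}

\begin{proof}
For $J=\emptyset$ this is \cite[Theorems 1.1 and 1.2]{Wil16}. They are stated
for the stalk, whose dual lattice is the submodule in (B2), and the primitive
subspaces of the two correspond. The sign $(-1)^{l(y)}$ occurring there is the
sign for $x=y$, and it is divided out in our $\beta$.

For general $J$, the functor $-\otimes_{R^{W_J}}R$ takes $B_x$ to the ordinary
indecomposable bimodule of $x$, up to a shift independent of $x$. The
Frobenius trace $\partial_J:R\to R^{W_J}$ induces the form
$\langle a\,\partial_J(rr'),b\rangle$ on pairs $a\otimes r$, $b\otimes r'$,
and we normalize the form on $B_x$ so that this is Williamson's form. Then the
functor commutes with adjoints and with $\chi_y$, so it gives an isometry from
$M_y(B_x)$ to its ordinary counterpart. Over the fraction field of $R$ the
bimodule $B_x$ is the orthogonal sum of its eigenspaces for the right action,
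so $\beta$ is generically nondegenerate and the isometry is injective. It is
bijective since the graded ranks agree.
\end{proof}

\section{Polarizing Rouquier complexes}

\begin{para}\label{f}
Choose $\varpi\in V^*$ with $\langle\varpi,\alpha_s^\vee\rangle$ zero for
$s\in J$ and positive otherwise. Let $z$ be right multiplication by $\varpi$.
It is a self-adjoint endomorphism of the identity functor of $\cB$, and acts
on $M_y$ by $y\varpi$. Fix $x\in\Lambda$ and put $L=z-x\varpi$, where
$x\varpi$ acts from the left. On $M$ and $N$ this operator is the scalar
\[
f=f(y,x)=\langle y\varpi-x\varpi,\gamma\rangle .
\]
Let $\gamma$ be dominant with stabilizer $W_I$. Each step of a chain of
reflections from $yW_J$ up to $xW_J$ adds a positive multiple of a positive
root to $y\varpi-x\varpi$. So for $y\le x$ we have $f\ge0$, with equality if
and only if $x\in W_IyW_J$. In case of equality $f(y,w)=0$ for all
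$y\le w\le x$.
\end{para}

\begin{para}\label{pm}
A polarization of $E^i$ is \emph{standard} if the form on each $U^i_w$ is
definite of sign $(-1)^{(l(x)-l(w)-i)/2}$. Fix standard polarizations and put
$d=l(x)-l(y)$ and $N^i=N(E^i)$. If $N(B_w)$ satisfies
$\mathrm{HR}_{l(w)-l(y)}$ for all $B_w$ occurring in $E^i$, then $N^i$
satisfies $\mathrm{HR}_{d-i}$.

Suppose just that $\beta$ is nondegenerate on all filtration steps of all
$N^i$. Then $N^i=\bigoplus_kP^{i,k}$ orthogonally. Define a nondegenerate form
$(\,,\,)$ on $N^i$ by multiplying $\beta$ on $P^{i,k}$ by $(-1)^{(d-i-k)/2}$.
It is positive definite exactly when $\mathrm{HR}_{d-i}$ holds. Let $\dagger$
denote adjoints for $(\,,\,)$. Both $\partial$ and $\partial^*$ raise the
filtration by one. Hence $\partial=p+m$ with
\[
p:P^{i+1,k}\to P^{i,k+1},\qquad m:P^{i+1,k}\to P^{i,k-1},
\]
and comparing signs gives $\partial^*=p^\dagger-m^\dagger$. The map $p$ is the
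associated graded of $\partial$, and $p^2=0$.
\end{para}

\begin{theorem}\label{Lap}
There are standard polarizations of the $E^i$, with the given form on
$E^0=B_x$, such that $\partial\partial^*+\partial^*\partial=L$.
\end{theorem}

\begin{proof}
Start with any standard polarizations. Assume that the identity holds on $E^j$
for $j<i$. We achieve it on $E^i$ by changing the polarization of $E^{i+1}$.

Let $\cZ^j(B)$ be the image of $\Hom(B,E^{j+1})$ in $\Hom(B,E^j)$. By (B4) we
have exact sequences
\[
0\to\cZ^{j+1}(B)\to\Hom(B,E^{j+1})\to\cZ^j(B)\to0\qquad(j\ge0).
\]
Insert for $B$ the complex $(E^\bullet,\partial^*)$. The middle complex is
isomorphic by adjunction to $\Hom(E^{j+1},E^\bullet)$. This is exact
everywhere, because $E^{j+1}$ involves only $B_w$ with $w<x$. By descending
induction all the complexes $\cZ^j(E^\bullet)$ are exact.

Consider the self-adjoint endomorphism $C=L-\partial^*\partial$ of $E^i$. If
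$i>0$, the identity on $E^{i-1}$ gives $\partial C=0$ and therefore also
$C\partial^*=0$. If $i=0$, then $\chi_x(C)=0$. In both cases $C$ is a cycle of
$\cZ^i(E^\bullet)$, hence a boundary. Thus
\begin{equation}\label{Z}
L=\partial^*\partial+\partial Z\partial^*\qquad\text{on }E^i
\end{equation}
for an endomorphism $Z$ of $E^{i+1}$ of degree zero. We may replace $Z$ by
$(Z+Z^*)/2$. Then $Z$ is a collection of self-adjoint operators $Z_w$ on the
definite spaces $U^{i+1}_w$.

We claim that all $Z_w$ are positive. Assume this for $w>y$, where $y<x$.
Choose $\gamma$ regular dominant. By Theorem \ref{W} we have $M=N$ and all
forms $(\,,\,)$ are positive definite, and $f>0$. The part of \eqref{Z} which
preserves $k$ reads
\[
f=p^\dagger p-m^\dagger m+pZp^\dagger-mZm^\dagger .
\]
Let $\xi$ be a nonzero element of $U^{i+1}_y=P^{i+1,0}$. The $p$-complex is
$M_y(E^\bullet)\otimes_R\R$, which is exact by (B4), and it vanishes in
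negative degrees. So $p$ is injective on $P^{i+1,0}$, and we can write
$\xi=p^\dagger a$ with $a\in pP^{i+1,0}$. Then $pa=0$, and
\[
(\xi,Z\xi)=f\,(a,a)+(ma,ma)+(m^\dagger a,Zm^\dagger a).
\]
The vector $m^\dagger a\in P^{i+1,2}$ lies in the summands with $w>y$. Hence
$(\xi,Z\xi)>0$, which proves the claim.

Replace the form on $U^{i+1}_w$ by its composite with $Z_w^{-1}$. The new
polarization is standard, and the new adjoint of $\partial:E^{i+1}\to E^i$ is
$Z\partial^*$. Now \eqref{Z} is the required identity.
\end{proof}

\section{Hard Lefschetz on the walls}\label{HL}

\begin{theorem}\label{wall}
Let $\gamma\in V$ be dominant with stabilizer $W_I$, and let $y\le x$ in
$\Lambda$. Then $N(B_x)$ satisfies $\mathrm{HR}_{l(x)-l(y)}$, and
$\sum_k\dim P^k\,v^k=g^I_{y,x}$.
\end{theorem}

\begin{proof}
We fix $y$ and use induction on $x$. The case $x=y$ is trivial. Let $x>y$ and
polarize $E^\bullet$ as in Theorem \ref{Lap}. By induction $N^i$ satisfies
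$\mathrm{HR}_{d-i}$ for $i\ge1$. By (B4) the map $\partial$ sends
$(N^1)^{\le k-1}$ onto $(N^0)^{\le k}$ for every $k$. In particular
$\partial^*$ is injective on $N^0$.

Nondegeneracy follows by the weak Lefschetz argument of \cite{EW14,Wil16}. Let
$k\equiv d$ modulo $2$, and let $a\in(N^0)^{\le k}$ be orthogonal to
$(N^0)^{\le k}$. Then $\partial^*a$ lies in $(N^1)^{\le k+1}$ and is
orthogonal to $(N^1)^{\le k-1}$, so it lies in the definite space $P^{1,k+1}$.
But $\beta(\partial^*a,\partial^*a)=f\beta(a,a)=0$. Hence $\partial^*a=0$ and
$a=0$.

Now \ref{pm} applies. The part of Theorem \ref{Lap} which preserves $k$ is
\begin{equation}\label{box}
pp^\dagger+p^\dagger p=f+mm^\dagger+m^\dagger m .
\end{equation}
On $N^0$, the part which lowers $k$ by two is $mp^\dagger=0$. Let $a\in N^0$.
As $p:N^1\to N^0$ is onto and $N^1$ is positive definite, we have $a=pb$ with
$b$ in $(\ker p)^\perp=p^\dagger N^0$. Then $mb=0$ and $p^\dagger b=0$.
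Evaluating \eqref{box} on $b$ gives
\[
(a,a)=f\,(b,b)+(m^\dagger b,m^\dagger b)\ge0 .
\]
The form $(\,,\,)$ on $N^0$ is nondegenerate, so it is positive definite. This
is $\mathrm{HR}_d$.

It remains to compute $G_{w}=\sum_k\dim P^k(N(B_w))\,v^k$. Suppose
$f(y,x)>0$. Then the left side of \eqref{box} is positive definite, so the
$p$-complex is exact. Since $p$ preserves $i+k$, we get
$\sum_wG_wk_{w,x}=0$.

Suppose $f(y,x)=0$ and $x>y$. We claim $N(B_x)=0$. By \ref{f} and induction,
$N(B_w)=0$ for $y<w<x$, so $N^1=U^1_y$ is definite. Since
$\beta(\partial^*a,\partial^*a)=0$ for all $a\in N^0$ and $\partial^*$ is
injective, the claim follows. So in this case $\sum_wG_wk_{w,x}=k_{y,x}$,
which also holds for $x=y$.

Altogether the row vector $Gk$ is the row $(k_{y,x})_x$ with its entries
outside $W_IyW_J$ replaced by zero. Multiplying by $h$ gives
$G_x=g^I_{y,x}$.
\end{proof}

\begin{corollary}\label{basis}
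Let $R\to\R[\hbar]$ be the restriction to the line through $\gamma$. Then
$M_y(B_x)\otimes_R\R[\hbar]$ has a homogeneous basis consisting of vectors in
the radical of $\beta$ and of vectors $e_1,\dots,e_r$, of degrees
$k_1,\dots,k_r$, such that
\[
\beta(e_i,e_j)=\pm\delta_{ij}\hbar^{k_i},\qquad \sum_iv^{k_i}=g^I_{y,x}.
\]
Modulo $\hbar$ the module is spanned by the $e_i$ and by maps which factor
through some $B_w$ with $w\in W_IyW_J$ and $w\neq y$.
\end{corollary}

\begin{proof}
Our module is the Rees module of $M(B_x)$. Lift suitably scaled orthogonal
bases of the $P^k$ to $M^{\le k}$, add a basis of the radical adapted to the
filtration, and homogenize. This proves the first statement.

Let $Q$ be the kernel of the surjection of functors $\gr M\to\gr N$. If
$f(y,x)>0$, both functors are exact on $E^\bullet$, so
$Q(B_x)=\partial Q(E^1)$. Also $Q(B_y)=0$. By induction $Q$ is generated by
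its values on the $B_w$ with $w>y$ and $f(y,w)=0$.
\end{proof}

\section{The bimodules for tilting modules}\label{BT}

\begin{para}\label{Fie}
In the setting of \ref{setO} let $V$ be the space of real weights. After
rescaling the roots it is a representation as in \ref{facts}. Let $\hat R$ be
the completion of $R\otimes\C$ at the origin, and put
$\lambda'=-\lambda-2\rho$. We use two known equivalences.

First, $\cB\otimes_R\hat R$ is equivalent to the category of finitely
generated projectives in the block of $\lambda'$ deformed over $\hat R$, with
$B_x$ going to the projective cover of the Verma module of weight
$x\cdot\lambda'$. Homomorphisms between these projectives commute with base
change. This is the Struktursatz together with the description of the
translation functors, see \cite{So90,Fie06,Fie08} and
\cite[Section 4]{SVV14}. In the affine case we take for $\varpi$ the linear
form $(\lambda'+\rho,-)$. The Casimir operator acts on the deformed Verma
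module of weight $y\cdot\lambda'$ by $2y\varpi$ plus a term independent of
$y$, so it corresponds to $2z$ plus that term.

Second, the tilting equivalence of \cite[Theorem 2.1]{So98} is an exact
contravariant equivalence on modules with a finite flag of ordinary or
parabolic Verma modules. It takes indecomposable projectives to indecomposable
tilting modules. In the ordinary case it sends the weight $x\cdot\lambda'$ to
$x\cdot\lambda$. In the parabolic case it sends it to $w_Ix\cdot\lambda$,
where $w_I$ is the longest element of the Weyl group of the Levi factor. That
theorem allows arbitrary finite dimensional representations of the Levi
factor. It therefore applies over each $A/\hbar^n$ and, in the limit, over
$A$, where it reverses the direction of deformation. Compare
\cite[2.6]{Fie06}.
\end{para}

\begin{para}
For the rest of this section and the next we are in the setting of
\ref{setQ}. We let $\gamma\in V$ be the dominant direction which vanishes on
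the finite roots, so that it only changes the level. Put
$\cB_\hbar=\cB\otimes_R\C[\hbar]$ and $\cB_0=\cB_\hbar/\hbar$. Let $\cT$ be
the quotient of $\cB_0$ by the maps factoring through sums of $B_w$ with $w$
bad.

The ribbon element of the quantum group over $A$, or its inverse, acts on
$\Delta_A(\mu)$ by $q^{(\mu,\mu+2\rho)}$. On $T_A(\mu)$ divide it by
$\zeta^{(\mu,\mu+2\rho)}$ and take the logarithm. This gives an endomorphism
$z'$ of the identity functor on deformed tilting modules, with
\begin{equation}\label{rib}
\chi_\mu(z')=(\mu,\mu+2\rho)\,\hbar .
\end{equation}
\end{para}

\begin{proposition}\label{Phi}
Assume {\rm(b)}, or assume {\rm(a)} and $\nu=0$. Then there is a fully
faithful functor $\Phi$ from $\cT$ to $U_\zeta$-mod with
$\Phi(B_x)=T(x\cdot\nu)$ for good $x$. In case {\rm(b)} we can arrange that
$\Phi(z)$ is a nonzero multiple of $z'$ modulo $\hbar$.
\end{proposition}

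\begin{proof}
Assume (b). Extend $\nu$ to an affine weight $\hat\nu$ of shifted level
$\kappa$ and Casimir eigenvalue zero. Then $\lambda=w_I\cdot\hat\nu$ is as in
\ref{setO}, and conjugation by $w_I$ identifies its integral Weyl group with
our $(W,S)$. By \ref{Fie}, $\cB_0$ is the category of finitely generated
projectives in the block of $\lambda'$.

The $\g$-locally finite modules in this block form the Serre subcategory whose
simple objects have highest weights $x\cdot\lambda'$ with $x$ good. So its
category of projectives is $\cT$. Apply the parabolic tilting equivalence and
the duality of $\cB$, forget the derivation \cite[Section 8]{So98}, and apply
(b). This defines $\Phi$.

The tilting equivalence preserves the Casimir operator. Indeed, deform along
$\gamma$. The Casimir operator and its transport by the equivalence are
natural, and they agree on deformed parabolic Verma modules, because $-w_I$ is
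an isometry. Over $\C((\hbar))$ a deformed tilting module is a direct sum of
such modules. So the two operators agree over $A$, and then modulo $\hbar$.
After forgetting the derivation, the Casimir operator becomes $2\kappa$ times
the nilpotent part of $L_0$.

Finally, two balancings of the same braiding differ by a tensor automorphism
of the identity functor. Such an automorphism is scalar on tensor products of
simple modules. The Steinberg module $\mathit{St}$ is simple and projective
\cite{And03}, so every indecomposable projective is a summand of some
$X\otimes\mathit{St}\otimes\mathit{St}^*$ with $X$ simple. Hence the
automorphism is semisimple on all modules. So the nilpotent part of
$2\pi iL_0$ corresponds to $\pm z'$ modulo $\hbar$.

Assume (a) and $\nu=0$. By \cite{ABG04} the principal block is equivalent,
compatibly with the labels of simple objects, to the category of Iwahori
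constructible perverse sheaves on an affine Grassmannian. As a highest weight
category it is thus the same for all $\zeta$ satisfying (a). We may therefore
replace $\zeta$ by a root of unity of large prime order, where (b) holds.
\end{proof}

\section{Deforming quantum tilting modules}\label{DQ}

\begin{para}\label{paths}
We keep the assumptions of Proposition \ref{Phi}. An \emph{arrow} $y\to x$ is
an element of $\Hom^1(B_y,B_x)\otimes\C$. By (B1), nonzero arrows join only
comparable elements whose lengths have different parity. \emph{Paths} are
tensor products of composable arrows. A \emph{relation} is a combination of
paths of length two, with given endpoints, which vanishes in $\cB_0$. By
Lemma \ref{quad}, $\cB_0$ is presented by its arrows and relations, and so is
each full subcategory given by a finite lower ideal.

In $\cB_\hbar$ a relation $r$ takes the value $c(r)\hbar\cdot\mathrm{id}$ for
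a scalar $c(r)$, which is zero unless $r$ is a loop. Since $\cB_\hbar$ is
graded free over $\C[\hbar]$, it is presented by the equations
$r=c(r)\hbar$.

A loop $y\to w\to y$ is a \emph{peak} if $w>y$ and a \emph{valley} if $w<y$.
By (B4), the space of valleys maps isomorphically onto the degree two part of
$\End_{\cB_0}B_y$. So for each peak $a'a$ there is a unique relation
\[
r(a',a)=a'a-(\text{valleys}),
\]
and these span the loop relations. We have $c(r(a',a))\hbar=\chi_y(a'a)$.
\end{para}

\begin{para}
Put $T_x=T_A(x\cdot\nu)$ for good $x$ and $T_x=0$ for bad $x$. Lift the images
under $\Phi$ of the arrows, linearly, to maps between the $T_x$. Each
combination of paths $\pi$ then has a value $\tilde\pi$. Let $\cJ^k$ be the
$A$-span of the maps $\hbar^j\tilde\pi$ with $2j+\text{length}(\pi)\ge k$. By
Nakayama's lemma $\cJ^0$ contains all maps. Let $\cG$ be the associated graded
category.
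\end{para}

\begin{lemma}\label{flat}
The category $\cG$ is graded free over $\C[\hbar]$, with $\cG/\hbar=\cT$. For
good $y$ we have $\chi_{y\cdot\nu}(\cJ^{2j})\subset\hbar^jA$.
\end{lemma}

\begin{proof}
Choose bases of the morphism spaces of $\cT$ consisting of paths $b$. By (B2)
we may take the basis of each endomorphism ring to consist of the identity and
of paths through a lower vertex. The $\tilde b$ are $A$-bases of the spaces
$\Hom(T_y,T_x)$. Let $\cJ'^k$ be spanned by the $\hbar^j\tilde b$ with
$2j+\text{length}(b)\ge k$.

A path of length $k$ between good vertices differs from a combination of basis
paths of length $k$ by paths through bad vertices and by terms $\pi r\pi'$,
where $r$ is a relation. The former have value zero, and
$\tilde r\in\hbar\cJ^0$. Hence $\cJ^k\subset\cJ'^k+\hbar\cJ^{k-2}$, and
induction gives $\cJ^k=\cJ'^k$. Both statements follow, the second because
$\chi_{y\cdot\nu}$ kills the paths through a lower vertex.
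\end{proof}

\begin{para}\label{delta}
By Lemma \ref{flat}, a relation $r$ between good vertices has a value
$c'(r)\hbar\cdot\mathrm{id}$ in $\cG$, with $c'(r)=0$ unless $r$ is a loop.
Put $\delta=c'-c$. If $a'a$ is a peak from a good vertex $y$ through a bad
vertex $w$, then $\delta(r(a',a))=0$. Indeed $c'$ vanishes on this relation
since $T_w=0$, and $c$ vanishes by Corollary \ref{basis} since $g^I_{y,w}=0$.

We will use the following rule. Let $\Pi$ be a combination of paths of length
three between two good vertices, written as
\[
\Pi=\sum r_ia_i+\sum b_jr'_j
\]
with relations $r_i,r'_j$ and arrows $a_i,b_j$. Suppose that for some arrow
$u$ the value of $\Pi$ is $\hbar u$ both in $\cB_\hbar$ and in $\cG$. Then
\begin{equation}\label{rule}
\sum\delta(r_i)a_i+\sum\delta(r'_j)b_j=0,
\end{equation}
where only loops contribute. This holds because both categories are free over
$\C[\hbar]$, and $\cB_0$ and $\cT$ have the same arrows between good vertices.
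\end{para}

\begin{proposition}\label{rigid}
After multiplying the parameter $\hbar$ of $A$ by a nonzero scalar, we have
$\delta=0$.
\end{proposition}

\begin{proof}
In both cases we first fix the scalar. Then we show by induction on the good
element $x$ that $\delta(r(a',a))=0$ for all peaks $y\to x\to y$ with $y$
good. By \ref{delta} the induction hypothesis says that $\delta$ kills all
loop relations at good vertices which involve only vertices $<x$, or indeed
any whose peaks all lie below $x$.

\medskip
\emph{Case} (b). The norm of $x\varpi$ does not depend on $x$, and its finite
part has the same norm as $x\cdot\nu+\rho$. So
$\varepsilon(x)=\langle x\varpi,\gamma\rangle$ is an affine function, with
nonzero slope, of $(x\cdot\nu,x\cdot\nu+2\rho)$. Use \eqref{rib} and
Proposition \ref{Phi}. After rescaling $z'$ and $\hbar$, and adding a multiple
of $\hbar$ to $z'$, we have $z'\equiv\Phi(z)$ modulo $\hbar$ and
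$\chi_{x\cdot\nu}(z')=\varepsilon(x)\hbar$ for all good $x$.

By Theorem \ref{Lap}, the operator $z$ on $B_x$ equals
$z_x+\varepsilon(x)\hbar$ in $\cB_\hbar$, where
\[
z_x=\partial\partial^*=\sum_{w<x}\sum_i\pm\,u_{w,i}u_{w,i}^*
\]
is a sum of valleys and $(u_{w,i})_i$ is a basis of the arrows $w\to x$. The
class of $z'$ in $\cG$ is given by the same expression. So for an arrow
$a:y\to x$ with $y<x$ good, the element $\Pi=z_xa-az_y$ has the value
$(\varepsilon(y)-\varepsilon(x))\hbar a$ in both categories.

Write $\Pi$ as in \ref{delta}, using only vertices $\le x$. Among these
vertices there is no nonzero loop relation at $x$, so no $r_i$ is a loop. By
induction only the peaks through $x$ of the loops $r'_j$ contribute to
\eqref{rule}. They are read off from the component of $\Pi$ of type
$y\to x\to y\to x$, which is $\sum_i\pm u_{y,i}u_{y,i}^*a$. Thus
\[
\sum_i\pm\,\delta(r(u_{y,i}^*,a))\,u_{y,i}=0 .
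\]
The $u_{y,i}$ and the $u_{y,i}^*$ are bases, so the induction step follows.

\medskip
\emph{Case} (a). Here $J=\emptyset$. Let $s_0$ be the simple reflection
outside $I$, and let $a:e\to s_0$ and $a':s_0\to e$ span the arrows between
these vertices. We have $\End T_e=A$, and $\End T_{s_0}$ is spanned by the
identity and $\tilde a\tilde a'$. Since $z'$ commutes with $\tilde a$, formula
\eqref{rib} shows that $\tilde a'\tilde a$ divides $\hbar$. Thus
$c'(r(a',a))\ne0$. Also $c(r(a',a))\neq0$, because $g^I_{e,s_0}=v$. We rescale
$\hbar$ so that these two numbers agree.

If there is a nonzero arrow $e\to x$, then $x\in S$ by \cite[(2.3.e)]{KL79}.
This settles $y=e$. So let $e\neq y<x$ be good and fix an arrow $a':x\to y$.
The linear form $\varphi(b)=\delta(r(a',b))$ on the space $U_y^1$ of arrows
$y\to x$ defines a map $\varphi:E^1\to B_y$ of degree zero. We must show that
it vanishes.

We first prove $\varphi\partial=0$ in $\cT$. For good $w$, an element
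$\xi\in U^2_w$ gives the relation $\sigma=\partial\partial\xi=\sum b_km_k$,
with arrows $m_k:w\to y_k$ and $b_k:y_k\to x$, where $y_k<x$. By
Lemma \ref{quad} there are relations $r_k$ of the form $a'b_k$ minus paths
with vertices $<x$. For $y_k=y$ we take $r_k=r(a',b_k)$. The element
$a'\sigma-\sum r_km_k$ vanishes in $\cB_0$ and involves only vertices $<x$. It
can therefore be expressed through relations among those vertices. Subtracting
that expression, we get a presentation of $\Pi=0$. By induction \eqref{rule}
now says
\[
\sum_{y_k=y}\varphi(b_k)m_k=0,
\]
that is, $\varphi\partial\xi=0$.

Next we allow shifts $(n)$, where a map $B\to B'(n)$ has degree $n$. Let $E_x$
be the complex with $E^i(-i)$ in cohomological degree $-i$. We have shown that
$\varphi$ is a chain map $E_x\to B_y(-1)[1]$ over $\cT$. There are no
homotopies, since $\cT$ has no maps of negative degree.

Choose $t\in S$ with $yt<y$. Right tensoring with $B_t$ preserves the additive
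category generated by the shifts of bad objects. So it acts on our homotopy
category, and it is self-adjoint. As $B_y(-1)$ is a summand of $B_yB_t(-2)$,
the map $\varphi$ lies in a direct summand of
\[
\Hom(E_xB_t,\,B_y(-2)[1]).
\]
If $xt>x$, then $E_xB_t$ is homotopy equivalent to the complex induced from
the singular Rouquier complex of $x$ for $\{t\}$. By (B4) its term in degree
$-1$ is a sum of objects $B_w(-1)$. If $xt<x$, then
$E_xB_t\simeq E_{xt}B_t(1)$, and that term is a sum of objects $B_w$. In both
cases there is no nonzero map from it to $B_y(-2)$. Hence $\varphi=0$.
\end{proof}

\section{Proof of the main theorems \ref{MA} and \ref{MB}}

\begin{proof}[Proof of Theorem \ref{MA}]
By \ref{Fie} and the duality of $\cB$, the modules $T_A(x\cdot\lambda)$ form a
category equivalent to $\cB\otimes_RA$, with $B_x$ corresponding to
$T_A(x\cdot\lambda)$. Here $R\to A$ is restriction to the line through
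$\gamma$, up to the sign of $\hbar$. The forms $\chi_y$ and
$\chi_{y\cdot\lambda}$ correspond: both take the value $1$ on the identity and
kill $\Hom_{<y}$, which determines them by (B2). So by \ref{def} the
polynomial $a_{y\cdot\lambda,x\cdot\lambda}$ counts the nonzero elementary
divisors of $\beta$ on $M_y(B_x)\otimes_RA$. These are given by
Corollary \ref{basis}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MB}]
Assume first (b), or (a) with $\nu=0$. By Proposition \ref{rigid} and the
presentation in \ref{paths}, there is a graded $\C[\hbar]$-linear functor
$\cB_\hbar\to\cG$ taking each arrow to the class of its lift. It carries
$\chi_y$ to $\gr\chi_{y\cdot\nu}$, as both kill the paths through a lower
vertex.

Take $e_1,\dots,e_r$ from Corollary \ref{basis}, with $k_1\le\dots\le k_r$.
Write the $e_i$ and their adjoints as homogeneous combinations of paths over
$\C[\hbar]$. Let $\tilde e_i:T_y\to T_x$ and $\tilde e_i':T_x\to T_y$ be the
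values of these combinations. Then
\begin{equation}\label{gram}
\chi_{y\cdot\nu}(\tilde e_i'\tilde e_j)\in
\hbar^{(k_i+k_j)/2}(\pm\delta_{ij}+\hbar A).
\end{equation}

The space $\Hom(\Delta(y\cdot\nu),T(x\cdot\nu))$ is a quotient of
$M_y(B_x)\otimes_R\C$ in which maps through bad objects vanish. All elements
of $W_Iy$ other than $y$ are bad. By the second part of Corollary \ref{basis}
and Nakayama's lemma, the $\tilde e_i$ therefore span
$\Hom(\Delta_A(y\cdot\nu),T_x)$. Dually the $\tilde e'_i$ span
$\Hom(T_x,\nabla_A(y\cdot\nu))$. The matrix \eqref{gram} has nonzero
determinant, so both families are bases.

The first entry of this matrix has valuation $k_1$ and divides all the others.
After clearing its row and column, the remaining block again has the shape
\eqref{gram}. So the elementary divisors are $\hbar^{k_1},\dots,\hbar^{k_r}$,
and \eqref{anti} gives $a_{y\cdot\nu,x\cdot\nu}=n_{y,x}$.

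It remains to treat an arbitrary $\nu$ under (a). Let $\vartheta$ be the
translation over $A$ from the block of $\nu$ to that of $0$. For good
$x\in\Lambda$ we have $\vartheta T_A(x\cdot\nu)\cong T_A(x\cdot0)$, by
\cite[Remark 7.2.2]{So97} and the uniqueness of lifts. Since $y$ is longest in
$yW_J$, the highest weight of $\vartheta\Delta_A(y\cdot\nu)$ is $y\cdot0$, and
it occurs once. The adjoint translation takes $\Delta_A(y\cdot0)$ to
$\Delta_A(y\cdot\nu)$, and likewise for $\nabla_A$. So the adjunction maps
\[
\Delta_A(y\cdot0)\to\vartheta\Delta_A(y\cdot\nu),\qquad
\vartheta\nabla_A(y\cdot\nu)\to\nabla_A(y\cdot0)
\]
generate their $\Hom$ spaces and are bijective on highest weight spaces. Hence
adjunction identifies the pairings of \ref{def} for $(y\cdot\nu,x\cdot\nu)$
and for $(y\cdot0,x\cdot0)$, up to a unit of $A$. This gives
$a_{y\cdot\nu,x\cdot\nu}=a_{y\cdot0,x\cdot0}=n_{y,x}$.
\end{proof}

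\end{document}
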